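\documentclass{article}
\usepackage[letterpaper,margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{asm}{Assumption}[section]
\newtheorem{cond}{Condition}[section]

\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\gO}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\gA}{\mathcal{A}}
\newcommand{\gR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Anchor}{\textsf{Anchor}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rt}{root}

\title{Cube-Root Depth and Space for Solving\\ Linear Programs and Monotone Complementarity Problems}
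\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the parallel time and the memory needed to solve linear programs, convex quadratic programs and monotone linear complementarity problems of dimension $n$ to $L$ bits of accuracy. The interior point method of Renegar (Math.\ Program., 1988) and its descendants give circuit depth and space $\tO(\sqrt n\,L)$. To our knowledge, the exponent $1/2$ has not been improved for general instances, even with an unrestricted number of processors. We show that it is not optimal: depth and space $\tO(n^{1/3}L)$ suffice. More generally, for every $1\le k\le n$ we give a deterministic algorithm with depth $\tO(\sqrt{n/k}\,L)$ and work $2^{\tO(k)}\poly(n,L)$. Thus work $\exp(n^{\delta})\poly(L)$ buys a polynomial gain in depth for every fixed $\delta>0$. Whether polynomial work suffices for such a gain remains open.
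\end{abstract}

\section{Introduction}

Let $M\in\sR^{n\times n}$ be a matrix, not necessarily symmetric, with $\ip{x}{Mx}\ge0$ for all $x$, and let $q\in\sR^n$. The monotone linear complementarity problem (LCP) \cite{cps} asks for $x\in\sR^n$ with
\begin{equation}\label{eq:lcp}
x\ge0,\qquad Mx+q\ge0,\qquad \ip{x}{Mx+q}=0.
\end{equation}
This is the variational inequality of an affine monotone operator over the orthant. Its main example is the linear program (LP) $\min\{\ip{c}{y}: Ay\ge b,\ y\ge0\}$, whose optimality conditions are (\ref{eq:lcp}) with
\begin{equation}\label{eq:lp}
M=\begin{pmatrix}0&-A^\top\\ A&0\end{pmatrix},\qquad q=\begin{pmatrix}c\\-b\end{pmatrix}.
\end{equation}
Here $n$ counts variables and constraints together. Placing a positive semidefinite matrix in the upper left block gives convex quadratic programming.

Linear programming is P-complete \cite{dlr}, so polylogarithmic parallel time is not expected, and the question is which exponent can be attained. Write $L$ for the number of bits of accuracy. Karmarkar's method \cite{karmarkar} takes $\gO(nL)$ iterations. Renegar \cite{renegar} reduced this to $\gO(\sqrt n\,L)$, and Kojima, Mizuno and Yoshise \cite{kmy} obtained the same count for (\ref{eq:lcp}). An iteration solves a linear system, which takes polylogarithmic depth \cite{csanky,bcp}. These methods therefore give circuits of depth $\tO(\sqrt n\,L)$ and, by Borodin's simulation \cite{borodin}, algorithms that use $\tO(\sqrt n\,L)$ space. For LP, Lee and Sidford \cite{ls} replaced $n$ by the rank of the constraint matrix, which helps when that matrix is far from square.

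For general instances the square root has remained. Fewer iterations are known under special structure, such as unit-capacity flows \cite{madry} and M-matrices \cite{vladu,lst}. Allowing more processors does not obviously help. Trying all bases takes about $n$ levels of bounded fan-in gates, or about $n$ bits of memory, which is worse than an interior point method when $L$ is polylogarithmic. This leaves a basic question: \emph{is the factor $\sqrt n$ inherent in the depth and the space needed for high-accuracy linear programming?}

\paragraph{Our results.} We answer this question in the negative. Problem (\ref{eq:lcp}) can be solved in $\tO(n^{1/3}L)$ space, and by bounded fan-in circuits of depth $\tO(n^{1/3}L)$. Both bounds follow from a trade-off with depth $\tO(\sqrt{n/k}\,L)$ and work $2^{\tO(k)}\poly(n,L)$.

The result has two limitations. The work is superpolynomial whenever the gain is polynomial, so we do not settle the version of the question that insists on polynomial work. Also, our bounds depend on $n$ and not on the rank, so \cite{ls} remains better for very tall programs.

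Our approach takes the use of Halpern iteration from the optimal high-order method of Zhang, Chen, Pan, Liu, Yang and Zhang \cite{source}. They start each resolvent computation in a Halpern iteration from a predicted point. A term left over in their Lyapunov inequality bounds the prediction errors, and in this way $T$ steps cover $T^{3/2}$ times the radius of local convergence. We do not invoke their theorem, but our analysis has a similar feedback between an anchored inequality and the distance from a predicted point. In our setting the leftover term measures complementarity. It controls the next prediction error once the variables are suitably rescaled, and it also shows that a suitable rescaling can be recovered from rough values of only $\tO(k)$ coordinates of the target. With these values, $\tO(T)$ steps handle a distance of order $\sqrt k\,T^{3/2}$. Advancing along the central path by a constant factor requires a distance of order $\sqrt{nT}$, which gives $T\asymp\sqrt{n/k}$. The algorithm tries all possible values.

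\paragraph{AI Usage.} This manuscript, including its proofs, was produced by an AI model.

\subsection{Related Works}

\paragraph{Anchoring and splitting.} Halpern's iteration \cite{halpern} was used to accelerate high-order methods for variational inequalities in \cite{note}. The optimal exponent was reached in \cite{source}, and also in \cite{matching,jy}. The map to which we apply it is the Peaceman--Rachford operator \cite{lm}, written in Minty's coordinates \cite{minty}. Halpern-type splitting methods for LP appear in \cite{luyang,hpr}, and splitting applied to a barrier problem appears in \cite{abip}. Alternating a first-order routine with diagonal rescaling is the basis of Chubanov's method \cite{chubanov}, and Xiong and Freund \cite{xf} study rescalings taken from the central path.

\paragraph{Sampling and short descriptions.} Our guessed coordinates resemble the sampled vertices that cut long paths into short pieces in the parallel search of Ullman and Yannakakis \cite{uy}, and the few edges that are boosted in M\k{a}dry's flow algorithm \cite{madry}. We analyze them by the leave-one-out argument of Clarkson \cite{clarkson} and G\"artner and Welzl \cite{gw}. To pass from most coordinates to all of them, we use the minimax-and-majority argument of Moran and Yehudayoff \cite{my}. At low accuracy, matrix games have strategies with support $\tO(\eps^{-2})$ \cite{ly} and can be solved with $\tO(\eps^{-2/3})$ matrix--vector products \cite{kos}. These bounds are polynomial in $1/\eps$, whereas ours are nearly linear in $\log(1/\eps)$.

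\section{Preliminaries}

\paragraph{Notations.} The norm $\|\cdot\|$ is Euclidean for vectors and spectral for matrices. Products, quotients and inequalities between vectors are taken coordinatewise, and $\one$ is the all-ones vector. The symbol $\tO$ suppresses powers of $\log(nL)$. For a vector $u>0$, we let $\rt(u)$ be the vector $d$ of integer powers of two with $u/2\le d^2<2u$.

\subsection{Problem Setup}

\begin{asm}\label{asm:mono}
The matrix $M$ is monotone, that is, $\ip{x}{Mx}\ge0$ for every $x$.
\end{asm}

\begin{asm}\label{asm:sol}
We have $n\ge2$, $\|M\|\le1$ and $\|q\|\le1$. We are given an integer $R\ge1$ such that (\ref{eq:lcp}) has a solution $x^*$ with $\|x^*\|\le R$.
\end{asm}

\begin{asm}\label{asm:bits}
The tolerance $\eps\in(0,1)$ and each entry of $M$ and $q$ are quotients of $L$-bit integers, and $nR\le2^L$.
\end{asm}

The norm bounds can be arranged by dividing $M$, $q$ and $\eps$ by a common factor. Note that $L$ measures single numbers and not the whole input. For polynomially bounded data and $\eps=1/\poly(n)$, we have $L=\gO(\log n)$.

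\begin{dfn}
A vector $x\ge0$ is an $\eps$-solution of (\ref{eq:lcp}) if $Mx+q\ge-\eps\one$ and $\ip{x}{Mx+q}\le\eps$.
\end{dfn}

For (\ref{eq:lp}), this is a primal-dual pair whose constraint violations and duality gap are at most $\eps$.

Our model is that of uniform Boolean circuits, and work means circuit size. Space is the work space of a Turing machine with read-only input and write-only output. We use that rational arithmetic, rounding, approximate square roots, medians, and products and inverses of rational matrices are in logspace-uniform $\mathrm{NC}^2$ \cite{csanky,bcp}. On inputs of length $\poly(n,L)$ they therefore take depth and space $\gO(\log^2(nL))$ \cite{borodin}. We call a batch of polynomially many such operations an \emph{elementary step}.

\subsection{Central Points}

For an instance $(M,q)$, let $\gA=\{(x,s):s=Mx+q\}$. A pair $p=(x,s)\in\gA$ is \emph{feasible} if $x,s\ge0$, and its \emph{gap} is $\ip xs$. If $M$ is monotone, the gap is a convex function on $\gA$, and
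\begin{equation}\label{eq:mono}
\ip{x-x'}{s-s'}\ge0\qquad\text{for all }(x,s),(x',s')\in\gA.
\end{equation}
We need one classical fact about the central path.

\begin{prop}[{\cite[Chapter 4]{kmny}}]\label{prop:center}
Let $M$ be monotone and suppose that $\gA$ contains a pair with $x,s>0$. Then for each $\mu>0$ there is a feasible pair with $xs=\mu\one$.
\end{prop}

\subsection{Resolvent Operators}

For a scaling vector $d>0$ and any pair $p=(x,s)$, put
\[
w_d(p)=x/d+ds,\qquad z_d(p)=x/d-ds.
\]
Both maps are linear in $p$. For two pairs $p,p'$ and each coordinate $j$,
\begin{equation}\label{eq:minty}
w_d(p-p')_j^2-z_d(p-p')_j^2=4(x_j-x_j')(s_j-s_j').
\end{equation}

\begin{dfn}
For monotone $M$ and $D=\diag(d)$, the reflected resolvent is
\[
\gR_d(w)=2(I+DMD)^{-1}(w-Dq)-w.
\]
\end{dfn}

\begin{prop}\label{prop:reflect}
For every $w$ there is exactly one $p\in\gA$ with $w_d(p)=w$, and it satisfies $z_d(p)=\gR_d(w)$. The map $\gR_d$ is non-expansive.
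\end{prop}

\begin{proof}
On $\gA$, the equation $w_d(p)=w$ reads $(I+DMD)(x/d)=w-Dq$. The matrix is invertible because $DMD$ is monotone. Moreover $z_d(p)=2x/d-w$. Non-expansiveness follows by summing (\ref{eq:minty}) over $j$ and applying (\ref{eq:mono}).
\end{proof}

\section{Main Result}

\begin{thm}\label{thm:main}
Under Assumptions \ref{asm:mono}--\ref{asm:bits}, an $\eps$-solution can be computed deterministically in space $\tO(n^{1/3}L)$, and by bounded fan-in circuits of depth $\tO(n^{1/3}L)$. For every integer $1\le k\le n$, it can also be computed by unbounded fan-in circuits with
\[
\text{depth }\ \tO\big(\sqrt{n/k}\;L\big)\qquad\text{and}\qquad\text{size }\ 2^{\gO(k\log^3n)}\poly(n,L).
\]
\end{thm}

For example, consider a linear or convex quadratic program with polynomially bounded data and primal-dual solutions, such as the LP of an $n\times n$ matrix game. It can be solved to accuracy $1/\poly(n)$ in $\tO(n^{1/3})$ space, where interior point methods give $\tO(\sqrt n)$. For any fixed $0<\delta<1/2$, it can be solved in depth $\tO(n^{1/2-\delta})$ with work $\exp(\tO(n^{2\delta}))$.

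The algorithm has two loops. The outer loop follows the central path in long steps and enumerates a short advice string for each step. The inner loop carries out one step given the right advice.

\section{Outer Loop: Long Steps with Verified Advice}

The outer loop stores only a scaling vector and a level. The following property of this state can be tested exactly with one matrix inversion.

\begin{dfn}
For a vector $d>0$ and a number $r>0$, the state $(d,r)$ is \emph{balanced} if $\|\gR_d(2r\one)\|_\infty\le r$.
\end{dfn}

By Proposition \ref{prop:reflect}, this means that for the pair $(x,s)\in\gA$ with $x/d+ds=2r\one$, all entries of $x/d$ and $ds$ lie in $[r/2,3r/2]$. That pair is then feasible and has $xs\le r^2\one$.

To obtain a first balanced state we add an artificial variable, in the spirit of \cite{kmy}. Set $N=n+1$ and
\begin{equation}\label{eq:embed}
\rho=8nR,\quad g=\rho\one-\rho M\one-q,\quad \kappa=\rho^2+\rho\ip g\one,\quad
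\bar M=\begin{pmatrix}M&g\\-g^\top&0\end{pmatrix},\quad \bar q=\begin{pmatrix}q\\ \kappa\end{pmatrix}.
\end{equation}
The matrix $\bar M$ is monotone. Algorithm \ref{alg:outer} works on this instance and tries all advice strings of a length $B$ that we fix later.

\begin{algorithm}[htbp]
\caption{\textsf{Long-Step-Rescaling}$(M,q,R,\eps)$}\label{alg:outer}
\begin{algorithmic}[1]
\State Form $(\bar M,\bar q)$ by (\ref{eq:embed}), and set $d=(1,\dots,1,1/\rho)$ and $r=\rho$
\While{$Nr^2>\eps$}
\State $r\gets r/2$, and $(M',q')=(D\bar MD,\ D\bar q/r)$ with $D=\diag(d)$
\State Compute $v^\pi=\textsf{Pinned-Halpern}(M',q',\pi)$ for all $\pi\in\{0,1\}^B$
\State Take the first $\pi$ for which $(v^\pi,1)$ is balanced for $(M',q')$, and set $d\gets d\,v^\pi$
\EndWhile
\State \textbf{return} the first $n$ entries of $D(I+D\bar MD)^{-1}(2r\one-D\bar q)$, with $D=\diag(d)$
\end{algorithmic}
\end{algorithm}

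\begin{cond}\label{cond:inner}
On every input, \textsf{Pinned-Halpern} either fails or returns a positive vector of $\gO(\log N)$-bit rationals. If $(M',q')$ is a monotone instance of dimension $N$ for which $(\one,2)$ is balanced, then for some $\pi\in\{0,1\}^B$ it returns a vector $v$ for which $(v,1)$ is balanced.
\end{cond}

Wrong advice does no harm, since Algorithm \ref{alg:outer} tests each candidate.

\begin{thm}\label{thm:outer}
Under Assumptions \ref{asm:mono}--\ref{asm:bits} and Condition \ref{cond:inner}, Algorithm \ref{alg:outer} stops after $\gO(L)$ iterations and returns an $\eps$-solution.
\end{thm}

\begin{proof}
The vector $\bar x=(\rho\one,1)$ has $\bar M\bar x+\bar q=(\rho\one,\rho^2)$, so the initial state is balanced for $(\bar M,\bar q)$. Within an iteration, the map $(x,s)\mapsto(x/(rd),\,ds/r)$ carries the affine set of $(\bar M,\bar q)$ onto that of $(M',q')$. Hence $(v,t)$ is balanced for $(M',q')$ exactly when $(dv,rt)$ is balanced for $(\bar M,\bar q)$. By induction and Condition \ref{cond:inner}, every iteration finds a string $\pi$ and ends in a balanced state. The number of iterations is $\gO(\log(N\rho^2/\eps))=\gO(L)$.

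The final state gives a feasible pair $(\bar x,\bar s)$ with gap $G\le Nr^2\le\eps$. Write $\bar x=(x,\tau)$, where $x$ is the output. From Assumption \ref{asm:sol},
\[
\kappa=\rho^2\big(1+n-\ip{\one}{M\one}\big)-\rho\ip q\one\ge\rho^2-\rho\sqrt n\ge0,\qquad \|g\|\le3\rho\sqrt n .
\]
It follows that $\kappa-\ip g{x^*}\ge\rho^2-4\rho\sqrt nR\ge\rho^2/2$. So $\bar x^*=(x^*,0)$ and $\bar s^*=\bar M\bar x^*+\bar q$ form a feasible pair with gap zero, and the last entry of $\bar s^*$ is at least $\rho^2/2$. By (\ref{eq:mono}),
\[
\tau\rho^2/2\le\ip{\bar x}{\bar s^*}+\ip{\bar x^*}{\bar s}\le G .
\]
Thus $\|\tau g\|\le6\sqrt n\,G/\rho\le\eps$, and $Mx+q+\tau g\ge0$ gives $Mx+q\ge-\eps\one$. Finally, $G=\ip x{Mx+q}+\kappa\tau$, so $\ip x{Mx+q}\le\eps$.
\end{proof}

\section{Inner Loop: Pinned Halpern Iteration}

We now construct a subroutine that meets Condition \ref{cond:inner}. Fix a monotone instance of dimension $N$ for which $(\one,2)$ is balanced, and let $\gA$ and $\gR_d$ refer to this instance. We use the parameters
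\begin{equation}\label{eq:para}
T=\big\lceil\sqrt{20N/k}\,\big\rceil,\qquad \lambda=\frac1{128T},\qquad \eta=\frac1{1000N}.
\end{equation}

Two feasible pairs play a role. The \emph{start} $p^0=(x^0,s^0)$ is defined by $x^0+s^0=4\one$. The algorithm can compute it, its entries lie in $[1,3]$, and its gap is at most $4N$. The \emph{target} $p^*=(\xi,\sigma)$ satisfies $\xi\sigma=\one$. It exists by Proposition \ref{prop:center} and is unknown to the algorithm. By (\ref{eq:mono}),
\begin{equation}\label{eq:mass}
\|\xi\|_1+\|\sigma\|_1\le\ip\xi{s^0}+\ip{x^0}\sigma\le\ip{x^0}{s^0}+\ip\xi\sigma\le5N.
\end{equation}
In particular, $1/(5N)\le\xi_j\le5N$ for all $j$.

\subsection{The Anchored Subproblem}

For $\alpha,\beta,\tau\ge0$, consider the plane curve
\[
\Gamma(\alpha,\beta,\tau)=\{(x,s)\in\sR^2:\ x\ge\alpha,\ s\ge\beta,\ (x-\alpha)(s-\beta)=\tau^2\}.
\]
It is a hyperbola when $\tau>0$ and a corner when $\tau=0$. Given $d>0$, a pair $p$ has $(x_j,s_j)\in\Gamma(\alpha,\beta,\tau)$ if and only if $w_d(p)_j=h_j(z_d(p)_j)$, where
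\[
h_j(z)=\alpha/d_j+\beta d_j+\sqrt{(z-\alpha/d_j+\beta d_j)^2+4\tau^2}.
\]
This function is $1$-Lipschitz.

Choose one curve $\Gamma_j$ for each coordinate, and let $h$ apply the functions $h_j$ coordinatewise. For a predicted pair $\hat p$, the Halpern iteration with constant weight $\lambda$ is
\begin{equation}\label{eq:halpern}
z^{t+1}=\lambda\,z_d(\hat p)+(1-\lambda)\,\gR_d(h(z^t)),\qquad z^0=z_d(\hat p).
\end{equation}
The update is a $(1-\lambda)$-contraction, so it has a unique fixed point $z$. We write $\Anchor(d,\hat p,\Gamma)$ for the pair $p$ with $z_d(p)=z$ and $w_d(p)=h(z)$. Each coordinate of $p$ lies on its curve, but $p$ need not belong to $\gA$.

\begin{lem}\label{lem:anchor}
Let $p=(x,s)=\Anchor(d,\hat p,\Gamma)$.
\begin{enumerate}
\item[(a)] Every $p'=(x',s')\in\gA$ satisfies $-\ip{x-x'}{s-s'}\le\frac\lambda4\|z_d(\hat p-p')\|^2$.
\item[(b)] If $p'=(x',s')=\Anchor(d,\hat p,\Gamma')$, where $\Gamma'$ differs from $\Gamma$ only in coordinate $j$, then $(x_j-x_j')(s_j-s_j')\ge0$.
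\end{enumerate}
\end{lem}

\begin{proof}
(a) By Proposition \ref{prop:reflect}, $z_d(p')=\gR_d(w_d(p'))$. Subtracting this from the fixed point equation gives
\[
z_d(p-p')=\lambda\,z_d(\hat p-p')+(1-\lambda)\big(\gR_d(w_d(p))-\gR_d(w_d(p'))\big).
\]
The squared norm is convex and $\gR_d$ is non-expansive, so
\[
\|z_d(p-p')\|^2\le\lambda\|z_d(\hat p-p')\|^2+\|w_d(p-p')\|^2 .
\]
Now apply (\ref{eq:minty}).

(b) Subtracting the two fixed point equations gives $\|z_d(p-p')\|\le\|w_d(p-p')\|$. For $i\ne j$, both pairs use the same $1$-Lipschitz function $h_i$, so $|w_d(p-p')_i|\le|z_d(p-p')_i|$. Therefore $|z_d(p-p')_j|\le|w_d(p-p')_j|$, and (\ref{eq:minty}) gives the claim.
\end{proof}

\begin{lem}\label{lem:compute}
Suppose the entries of $d$, $1/d$ and $\hat p$, and the parameters of all curves, are at most $N^{\gO(1)}$ in absolute value. Then $\gO(T\log N)$ steps of (\ref{eq:halpern}), with iterates rounded to $\gO(\log N)$ bits, suffice for the following task. For every $j$ with $\Gamma_j=\Gamma(0,0,\tau)$ and $\tau\ge1$, find an $\gO(\log N)$-bit rational within a factor $e^{\pm\eta}$ of the entry $x_j$ of $\Anchor(d,\hat p,\Gamma)$.
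\end{lem}

\begin{proof}
Since $\gR_d(w_d(p^0))=z_d(p^0)$, the initial error satisfies
\[
\lambda\|z^0-z\|\le\|\gR_d(h(z^0))-z^0\|\le\|h(z^0)-w_d(p^0)\|+\|z_d(p^0)-z^0\|\le N^{\gO(1)}.
\]
Carry out each step with error at most $\lambda\eta/2$. After $t$ steps the distance to $z$ is at most $(1-\lambda)^tN^{\gO(1)}+\eta/2$, which is at most $\eta$ for some $t=\gO(T\log N)$. On the curve $\Gamma(0,0,\tau)$ we have
\[
\ln x_j=\ln(d_j\tau)+\operatorname{arsinh}\big(z_j/(2\tau)\big).
\]
This is $\frac12$-Lipschitz in $z_j$ and is $\gO(\log N)$ in absolute value. An error of $\eta/2$ in $\ln x_j$ therefore remains available for the final rounding.
\end{proof}

\subsection{Control of Initial Distances}

Lemma \ref{lem:anchor}(a) is useful when the predicted pair is close to the target in the scaled Euclidean norm. The bound (\ref{eq:mass}) is only an $\ell_1$ bound, and a few large coordinates can make the Euclidean distance much larger. The next notion is what allows us to convert one kind of bound into the other.

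\begin{dfn}
A vector $u>0$ is an \emph{$a$-envelope} if $\xi\le au$ and $\sigma\le a/u$. Equivalently, $u_j\in[\xi_j/a,\ a\xi_j]$ for every $j$.
\end{dfn}

By (\ref{eq:mass}), $\one$ is a $5N$-envelope. We first show that a $16T$-envelope is enough to reach the target, with no advice. Algorithm \ref{alg:center} keeps an estimate $v$ of $\xi$ and anchors at the prediction $(v,1/v)$. Its scaling is the geometric mean of the estimate and the envelope.

\begin{algorithm}[htbp]
\caption{\textsf{Center}$(u)$}\label{alg:center}
\begin{algorithmic}[1]
\State $v=\one$, and $\Gamma_j=\Gamma(0,0,1)$ for all $j$
\For{$\lceil\log_2(300N)\rceil$ rounds}
\State $d=\rt(uv)$ and $(x,s)=\Anchor(d,(v,1/v),\Gamma)$
\State Replace $v$ by an approximation of $x$ within a factor $e^{\pm\eta}$
\EndFor
\State \textbf{return} $v$
\end{algorithmic}
\end{algorithm}

\begin{lem}\label{lem:center}
If $u$ is a $16T$-envelope, then Algorithm \ref{alg:center} returns a vector $v$ for which $(v,1)$ is balanced. Throughout the algorithm, the entries of $v$ and $1/v$ are at most $25N^2$.
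\end{lem}

\begin{proof}
We use the Lyapunov function
\[
\Phi(v)=\sum_{j}\Phi_j(v),\qquad \Phi_j(v)=\frac{\xi_j}{v_j}+\frac{v_j}{\xi_j}-2=\frac{(\xi_j-v_j)^2}{\xi_jv_j}.
\]
By (\ref{eq:mass}), $\Phi(\one)\le3N$. Put $a=16T$. In each round $uv/2\le d^2\le2uv$, so the envelope property gives
\[
\frac{(v_j-\xi_j)^2}{d_j^2}\le\frac{2\xi_j}{u_j}\,\Phi_j(v)\le2a\Phi_j(v),\qquad
d_j^2\Big(\frac1{v_j}-\sigma_j\Big)^2\le2u_j\sigma_j\,\Phi_j(v)\le2a\Phi_j(v).
\]
Hence the prediction $\hat p=(v,1/v)$ satisfies
\[
\|z_d(\hat p-p^*)\|^2\le8a\,\Phi(v).
\]
The anchored pair has $s=1/x$, so $-\ip{x-\xi}{s-\sigma}=\Phi(x)$. Lemma \ref{lem:anchor}(a) with $p'=p^*$ now yields
\[
\Phi(x)\le2a\lambda\,\Phi(v)=\Phi(v)/4 .
\]
The rounded vector $v^+$ therefore has
\[
\Phi(v^+)\le e^\eta\Phi(x)+2N(e^\eta-1)\le\Phi(v)/2+1/200 .
\]
Thus $\Phi\le3N$ in every round. So $v_j/\xi_j$ stays in $[1/(5N),5N]$, which gives the bound on the entries. At the end, $\Phi(v)\le1/50$.

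For the final $v$, we have $w_v(p^*)_j=2+\Phi_j(v)$ and $z_v(p^*)_j^2=\Phi_j(v)(\Phi_j(v)+4)$. By Proposition \ref{prop:reflect},
\[
\|\gR_v(2\one)\|\le\|z_v(p^*)\|+\|w_v(p^*)-2\one\|\le\sqrt{5\Phi(v)}+\Phi(v)<1. \qedhere
\]
\end{proof}

\subsection{Shrinking the Envelope with Few Pinned Coordinates}

It remains to pass from a $5N$-envelope to a $16T$-envelope. We halve the parameter repeatedly. Suppose that $u$ is an $a$-envelope with $a\ge16T$, and set
\begin{equation}\label{eq:round}
\theta=16T/a\in(0,1],\qquad d=\rt(u),\qquad \hat p=(1-\theta)p^0 .
\end{equation}
In the analysis we compare with the feasible pair $(1-\theta)p^0+\theta p^*$. The prediction $\hat p$ is the part of this pair that the algorithm knows.

The \emph{label} of coordinate $j$ is the integer $\ell_j=\lfloor\log_2\xi_j\rfloor$, which is $\gO(\log N)$ in absolute value. It determines the numbers $\alpha_j=\theta2^{\ell_j-1}$ and $\beta_j=\theta2^{-\ell_j-2}$. Because $\sigma_j=1/\xi_j$, they satisfy
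\begin{equation}\label{eq:pins}
\theta\xi_j/4\le\alpha_j\le\theta\xi_j/2,\qquad \theta\sigma_j/4\le\beta_j\le\theta\sigma_j/2 .
\end{equation}
To \emph{pin} a set $P\subseteq\{1,\dots,N\}$, we move the corner of each coordinate in $P$ from the origin to $(\alpha_j,\beta_j)$. Formally,
\[
\Gamma^P_j=\begin{cases}\Gamma(\alpha_j,\beta_j,0),&j\in P,\\ \Gamma(0,0,0),&j\notin P,\end{cases}
\qquad (x^P,s^P)=\Anchor(d,\hat p,\Gamma^P).
\]
The gap of this pair is small, whichever set is pinned.

\begin{lem}\label{lem:gap}
For every set $P$, we have $\ip{x^P}{s^P}\le5N$. Consequently, at most $k/4$ coordinates satisfy $x^P_js^P_j\ge T^2$.
\end{lem}

\begin{proof}
Write $(x,s)=(x^P,s^P)$ and $p'=(x',s')=(1-\theta)p^0+\theta p^*$. By convexity of the gap, $\ip{x'}{s'}\le4N$. The envelope property and (\ref{eq:mass}) give
\begin{equation}\label{eq:dist}
\|z_d(\hat p-p')\|^2=\theta^2\|z_d(p^*)\|^2\le2\theta^2\sum_j\Big(\frac{\xi_j^2}{u_j}+\sigma_j^2u_j\Big)\le10\,\theta^2aN\le160\,TN .
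\end{equation}

Fix $j$, and let $(\alpha,\beta)$ be the corner of $\Gamma_j^P$. Whether or not $j$ is pinned, (\ref{eq:pins}) and $p^0\ge0$ imply $\alpha\le x_j'/2$ and $\beta\le s_j'/2$. From $(x_j-\alpha)(s_j-\beta)=0$ we obtain
\[
x_js_j=\alpha s_j+\beta x_j-\alpha\beta\le\tfrac12\,(x_j's_j+s_j'x_j).
\]
This rearranges to $x_js_j-x_j's_j'\le-(x_j-x_j')(s_j-s_j')$. Summing over $j$, and applying Lemma \ref{lem:anchor}(a) and (\ref{eq:dist}), we get
\[
\ip xs\le4N+40\lambda TN\le5N .
\]
All products $x_js_j$ are nonnegative, and $5N/T^2\le k/4$ by (\ref{eq:para}).
\end{proof}

We now use the pinned coordinates to estimate the others. For $j\notin P$, we \emph{probe} coordinate $j$ by replacing $\Gamma^P_j$ with the hyperbola $\Gamma(0,0,T)$ and solving the anchored subproblem again. Let $(X,S)$ be coordinate $j$ of the result, so that $XS=T^2$. The \emph{candidate} $u_j^P$ is an approximation of $X/T$ within a factor $2$. For $j\in P$, we set $u_j^P=2^{\ell_j}$. Only the labels of $P$ are needed to compute all $N$ candidates.

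We say that $P$ \emph{misses} $j$ if
\[
j\notin P\qquad\text{and}\qquad x_j^{P\cup\{j\}}s_j^{P\cup\{j\}}\ge T^2 .
\]
This notion involves the label of $j$ and is used only in the analysis.

\begin{lem}\label{lem:probe}
If $P$ does not miss $j$, then $2\xi_j/a\le u_j^P\le a\xi_j/2$.
\end{lem}

\begin{proof}
For $j\in P$ this follows from $\xi_j/2\le u_j^P\le\xi_j$ and $a\ge16$. Let $j\notin P$, and let $(x,s)$ be coordinate $j$ of the pair pinned on $P\cup\{j\}$. Then $x\ge\alpha_j$, $s\ge\beta_j$ and $xs<T^2$.

That subproblem differs from the probe only in coordinate $j$. By Lemma \ref{lem:anchor}(b), $(X-x)(S-s)\ge0$. If $X<x$, then $S\le s$, and so $T^2=XS\le xs$, a contradiction. Hence $X\ge x\ge\alpha_j$. In the same way, $S\ge\beta_j$. Using (\ref{eq:pins}),
\[
\theta\xi_j\le4X\le8T\,u_j^P,\qquad \theta\sigma_j\le4S=4T^2/X\le8T/u_j^P .
\]
Since $8T/\theta=a/2$, the claim follows.
\end{proof}

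\begin{lem}\label{lem:majority}
Let $m$ be the smallest odd integer greater than $8\ln N$. There are sets $P_1,\dots,P_m$, each of size at most $k$, such that every coordinate is missed by fewer than $m/2$ of them.
\end{lem}

\begin{proof}
Let $\nu$ be any probability distribution on the coordinates. Draw $j_1,\dots,j_{k+1}$ independently from $\nu$, and let $Q$ be the set of values drawn. Call an index $i$ bad if the set of the other $k$ draws misses $j_i$. In that case $j_i$ was drawn only once, and $x^Q_{j_i}s^Q_{j_i}\ge T^2$. By Lemma \ref{lem:gap}, at most $k/4$ indices are bad. The draws are exchangeable, so
\[
\Pr\big[\{j_1,\dots,j_k\}\text{ misses }j_{k+1}\big]\le1/4 .
\]
Thus, for every $\nu$, some set of size at most $k$ misses coordinates of total $\nu$-measure at most $1/4$.

By the minimax theorem, there is a distribution on sets of size at most $k$ under which each fixed coordinate is missed with probability at most $1/4$. Draw $m$ sets independently from it. By Hoeffding's inequality, a given coordinate is missed by at least $m/2$ of them with probability at most $e^{-m/8}<1/N$. A union bound over the coordinates finishes the proof.
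\end{proof}

Algorithm \ref{alg:inner} reads these sets and their labels from the advice and takes the median of the candidates. It runs with the iteration counts and word lengths of Lemma \ref{lem:compute}. It fails if the advice is malformed or a number leaves the permitted range.

\begin{algorithm}[htbp]
\caption{\textsf{Pinned-Halpern}$(M',q',\pi)$}\label{alg:inner}
\begin{algorithmic}[1]
\State Compute $p^0$, and set $u=\one$ and $a=5N$
\While{$a\ge16T$}
\State Set $\theta$, $d$ and $\hat p$ by (\ref{eq:round})
\State Read sets $P_1,\dots,P_m$ of size at most $k$, with their labels, from the next block of $\pi$
\State Compute the candidates $u_j^{P_i}$ for all $i$ and $j$ in parallel
\State Set $u_j\gets\operatorname{median}\big(u_j^{P_1},\dots,u_j^{P_m}\big)$ for all $j$, and $a\gets a/2$
\EndWhile
\State \textbf{return} $\textsf{Center}(u)$
\end{algorithmic}
\end{algorithm}

\begin{lem}\label{lem:inner}
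Algorithm \ref{alg:inner} meets Condition \ref{cond:inner} with $B=\gO(k\log^3N)$. It consists of $\gO(T\log^2N)$ consecutive elementary steps.
\end{lem}

\begin{proof}
We build the advice one round at a time so that $u$ is always an $a$-envelope. This holds initially by (\ref{eq:mass}). Given the current $u$ and $a$, take the sets of Lemma \ref{lem:majority} with their true labels. By Lemma \ref{lem:probe}, for each $j$ more than half of the candidates lie in the interval $[2\xi_j/a,\ a\xi_j/2]$. Their median lies there too, so the new vector is an $(a/2)$-envelope. When the loop ends, $u$ is a $16T$-envelope and Lemma \ref{lem:center} applies.

There are $\gO(\log N)$ rounds. Each reads at most $mk$ indices and labels of $\gO(\log N)$ bits, which gives the value of $B$.

With this advice, the entries of $u$ and $1/u$ never exceed $25N^2$, and the same holds for $v$ by Lemma \ref{lem:center}. Hence Lemma \ref{lem:compute} applies to every subproblem, with absolute constants, and the algorithm does not fail. The two loops have $\gO(\log N)$ rounds in total. Each round forms $\gR_d$ by one matrix inversion and then runs $\gO(T\log N)$ Halpern steps on at most $mN$ subproblems at once.
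\end{proof}

We can now assemble the two loops.

\begin{thm}[Full version of Theorem \ref{thm:main}]
Let Assumptions \ref{asm:mono}--\ref{asm:bits} hold, let $1\le k\le n$, and put
\[
\Delta=\sqrt{n/k}\,\log^2n\,\log^2(nL).
\]
Algorithm \ref{alg:outer}, with Algorithm \ref{alg:inner} as its subroutine, returns an $\eps$-solution. It can be implemented
\begin{enumerate}
\item[(i)] by unbounded fan-in circuits of depth $\gO(L\Delta)$ and size $2^{\gO(k\log^3n)}\poly(n,L)$;
\item[(ii)] by bounded fan-in circuits of depth $\gO(L(\Delta+k\log^3n))$;
\item[(iii)] in deterministic space $\gO(L(\Delta+k\log^3n))$.
\end{enumerate}
For $k=\lceil n^{1/3}\rceil$, the bounds in (ii) and (iii) are $\tO(n^{1/3}L)$.
\end{thm}

\begin{proof}
Correctness follows from Theorem \ref{thm:outer} and Lemma \ref{lem:inner}. Each of the $\gO(L)$ outer iterations multiplies the entries of $d$ by $\gO(\log n)$-bit rationals. The inner iterates are rounded, so all data have length $\poly(n,L)$ and each elementary step takes depth and space $\gO(\log^2(nL))$. Running Algorithm \ref{alg:inner} on one advice string and testing its output therefore takes depth $\gO(\Delta)$ and size $\poly(n,L)$.

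For (i) and (ii), an outer iteration runs $2^B$ copies side by side and selects the first accepted output. The selection has size $2^{\gO(B)}\poly(n,L)$. It takes constant depth with unbounded fan-in, and depth $\gO(B)$ with bounded fan-in.

For (iii), recall that a composition of functions whose values have polynomial length can be evaluated by recomputing each intermediate bit when it is needed. The space used is the sum of the spaces of the functions, plus one logarithmic-size counter for each. One advice string can thus be processed in space $\gO(\Delta)$. An outer iteration goes through the strings with a $B$-bit counter and reuses this space, so it computes the next state in space $\gO(\Delta+B)$. Composing the $\gO(L)$ outer iterations in the same way gives the bound.
\end{proof}

\section{Conclusion and Future Work}

We have shown that linear programs, convex quadratic programs and monotone LCPs can be solved to $L$ bits in depth and space $\tO(n^{1/3}L)$. The reason is that a long step along the central path needs only $\tO(T)$ sequential Halpern steps once $\tO(n/T^2)$ bits about its endpoint are known. The main open question is whether these bits can be found without enumeration, so as to give depth $n^{1/2-\Omega(1)}L$ with polynomial work. It would also be interesting to replace $n$ by the rank, as in \cite{ls}, and to decide whether the exponent $1/3$ can be lowered.

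\end{document}
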